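# Optimal Decompositions of Ordered Operator Exponentials with Arbitrary Time Dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many two-qubit gates are needed to approximate the ordered exponential of a two-local Hamiltonian with arbitrary time dependence. Consider $n$ qubits with all-to-all couplings of bounded strength per qubit, an evolution time $T$ and an error $\epsilon$. When $T/\epsilon$ is polynomial in $n$, the worst-case cost is $nT\min_k(n^{k(k+1)}\xi)^{1/(2k+1)}$ to within one logarithm, where $\xi=nT/\epsilon$ for random circuits and $\xi=n^2T/\epsilon^2$ for fixed circuits. On a lattice the cost is $nT\exp\Theta(\sqrt{\log(nT/\epsilon)})$, and no fixed number of bounded derivatives changes this. The upper bounds are attained by product formulae that assume no smoothness, and the lower bounds hold for all circuits. It follows that gate complexity is at most almost linear in Nielsen's geometric complexity at long distances, but can exceed it by a factor superpolynomial in $n$.

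## I. Introduction

Quantum simulation, quantum control and the geometric approach to circuit complexity all rest on replacing a continuous evolution by a finite product of simple operations. The evolution is the ordered exponential $U=U(T)$ defined by
$$\partial_tU(t)=H(t)U(t),\qquad U(0)=1,\tag{1}$$
where $H(t)$ is an anti-Hermitian sum of one- and two-qubit terms. One asks how many factors are needed for an approximation
$$U\approx\prod_{j=1}^N e^{i\phi_jP_j}\tag{2}$$
with error $\epsilon$, where the $P_j$ are terms of $H$. More generally, one asks how many gates are needed in any circuit.

Wiebe, Berry, Høyer and Sanders [1] analysed Suzuki's formulae [2] for this problem. For a fixed number of terms with $2k$ bounded derivatives they obtained $N=O(T(T/\epsilon)^{1/2k})$. With control of all derivatives they obtained $N=Te^{O(\sqrt{\log(T/\epsilon)})}$. They also showed that the formulae can lose order when derivatives are missing. This left open how much of the overhead, and how much of the dependence on smoothness, is unavoidable.

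Regular time dependence is now well understood. Slowly varying lattice Hamiltonians need only $nT\,\mathrm{polylog}(nT/\epsilon)$ gates [3]. Product formulae achieve polylogarithmic overhead for constant $H$ [4], and an extension to analytic $H(t)$ is reported in [5]. The optimal number of queries to an oracle for $H(t)$ is also known [6], although that count leaves out the gates inside the oracle.

Less is known for arbitrary time dependence. Circuits of size polynomial in $n$, $T$ and $1/\epsilon$ exist [7, 8], which underlies the polynomial equivalence of geometric and gate complexity [7, 9]. Random sampling gives $O(n^2T^2/\epsilon)$ gates [10, 11]. Truncated Magnus expansions also avoid derivatives, and have been applied to lattices [12]. The gate lower bounds of [3, 13] are at most linear in the space-time volume of their hard instances.

Here we prove matching upper and lower bounds. The polynomial loss that [1] incurs at finite smoothness can be removed if the exponents are computed from iterated integrals of $H$. An overhead $e^{\Omega(\sqrt{\log(T/\epsilon)})}$ cannot be removed by any circuit.

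Sec. II fixes the model and Sec. III states the main results. Sec. IV constructs the decomposition. Sec. V gives a criterion for a family of evolutions to require large circuits, which we apply to the complete graph in Sec. VI and to lattices in Sec. VII. Sec. VIII combines the bounds and applies them to geometric complexity.

## II. Drives and Circuits

The qubits are the $n$ vertices of a graph $\Gamma$. A *string* $P$ is a tensor product of Pauli matrices other than the identity, and $v\in P$ means that $P$ acts nontrivially on qubit $v$. We call $e^{i\phi P}$ a rotation about $P$ by the angle $\phi$. The operator norm is $\|\cdot\|$, and $\|A\|_2=(2^{-n}\operatorname{tr}A^\dagger A)^{1/2}$.

**Definition 1.** A *drive* of duration $T$ is an operator $H(t)=i\sum_Ph_P(t)P$ on $[0,T]$, where each $P$ acts on a vertex or an edge of $\Gamma$, the $h_P$ are real and measurable, and
$$\sum_{P\ni v}|h_P(t)|\le1\quad\text{for all }v\text{ and }t.\tag{3}$$
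It is *$r$-smooth* if the $h_P$ are infinitely differentiable and their derivatives of each order up to $r$ also satisfy (3).

A *gate* is any unitary on at most two qubits, adjacent or not. A circuit may use ancillas, which start in $|0\rangle$ and are discarded. The distance between channels is half the diamond norm of their difference. For unitaries $U$ and $V$ it is at most $\|U-V\|$.

**Definition 2.** For a given drive, consider the least number of gates in a circuit within distance $\epsilon$ of $U$. Its supremum over all drives of duration $T$ on $\Gamma$ is $N_{\rm det}$. We define $N_{\rm ran}$ in the same way, using the infimum of the mean gate count over random circuits whose average channel is within $\epsilon$ of $U$.

Clearly $N_{\rm ran}\le N_{\rm det}$. These quantities measure circuit size and do not include the classical work of finding the circuit. The circuits we construct use no ancillas and act only along edges of $\Gamma$. Up to a phase, each of their gates is a product of $O(1)$ rotations, so they have the form (2).

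## III. Optimal Cost of Decomposition

Throughout we assume
$$T\ge1,\qquad 0<\epsilon\le\epsilon_0,\qquad T/\epsilon\le2^{n/3},\tag{4}$$
where $\epsilon_0$ is a sufficiently small absolute constant. Some upper limit on $T/\epsilon$ is necessary, because $O(4^n)$ gates suffice for every unitary.

**Definition 3.** For $q>1$ and $\xi\ge1$, let
$$\Phi(q,\xi)=\min_{k=0,1,2,\dots}\left(q^{k(k+1)}\xi\right)^{1/(2k+1)}.$$

Appendix A shows that the minimum is attained at $k=\lfloor\sqrt{\ln\xi/\ln q}\rfloor$. For this $k$ and all $\lambda,\lambda'\ge1$,
$$q^k\le\Phi(q,\xi)\le e^{\sqrt{\ln q\,\ln\xi}}\le q\,\Phi(q,\xi),\qquad \Phi(\lambda q,\lambda'\xi)\le\lambda^k\lambda'\,\Phi(q,\xi).\tag{5}$$

**Theorem 1.** *Let $\Gamma$ be the complete graph, and let $(N,\xi)$ be either $(N_{\rm ran},\,nT/\epsilon)$ or $(N_{\rm det},\,n^2T/\epsilon^2)$.*

*(a) For every $a>0$ there are $c_a,C_a>0$ such that, for large $n$ and $T/\epsilon\le n^a$,*
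$$c_a\frac{nT\,\Phi(n,\xi)}{\ln n}\le N\le C_a\,nT\,\Phi(n,\xi).$$

*(b) If $n\to\infty$ and $L=\ln\xi$ satisfies $L/\ln n\to\infty$, then*
$$N=T\exp\left[(1+o(1))\sqrt{L\ln(n/\sqrt L)}\right].$$

For example, when $T/\epsilon\le n^3$ the randomized cost is $n^2T(T/\epsilon)^{1/3}$ up to a logarithm. At unit time and constant error, a fixed circuit needs $n^{7/3}$ gates up to a logarithm, whereas $n^{2+o(1)}$ suffice for constant $H$ [14].

**Theorem 2.** *Let $\Gamma$ have maximum degree $\Delta$ and contain a path through all its vertices, as a rectangular lattice of any dimension does. Fix $r\ge0$ and put $L=\ln(nT/\epsilon)$. For $L$ sufficiently large in terms of $r$,*
$$nT\exp\left(\tfrac16\sqrt{L/(r+1)}\right)\le N_{\rm ran}\le N_{\rm det}\le nT\exp\left(C_\Delta\sqrt L\right).$$
*The lower bound holds even if only $r$-smooth drives are allowed.*

## IV. Decomposing Ordered Exponentials on Nested Time Grids

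This section proves the upper bounds. Commutators of higher degree are more numerous, but they are also smaller. We therefore accumulate each degree in a change of frame and apply it on its own time grid, with coarser grids for higher degrees. What remains is sampled at random.

Changes of frame controlled by local norms are familiar from the theory of fast periodic driving [15]. The sampling step is continuous qDRIFT [10, 11], with the mixing argument of [16] and the concentration argument of [17].

**Definition 4.** For $d\ge1$, let $B_d$ be the set of strings whose support lies in a connected set of at most $d+1$ vertices. Let $\mathcal L_d$ be the real span of $\{iP:P\in B_d\}$.

Strings with disjoint supports commute, so $[\mathcal L_a,\mathcal L_b]\subset\mathcal L_{a+b}$. A rotation about $P\in B_d$ takes at most $2d+1$ gates along edges. Indeed, two-qubit Clifford gates clear the leaves of a spanning tree one at a time, a one-qubit rotation is applied, and the Clifford gates are undone.

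**Theorem 3.** *Suppose that $|B_d|\le bnD^d$ for all $d$, where $b\ge1$ and $D\ge2$ is an integer. Put $\kappa=2e^4$ and $Q=16\kappa^2D$. For an integer $k\ge0$ and $\nu\ge Q^k$, put*
$$\zeta=nT\,Q^{k(k+1)}\nu^{-(2k+1)}.$$
*Every drive has a random circuit with $O(b(k+1)^2nT\nu)$ gates on average whose average channel is within $2\zeta$ of $U$. It also has a fixed circuit $V$ with $O(b(k+1)^2nT\nu)$ gates such that $\|V-U\|\le\zeta+12\sqrt{n\zeta}$.*

The main step is an exact rewriting of the evolution.

**Lemma 1.** *Under the hypotheses of Theorem 3, put $\mu=nTQ^{k(k+1)/2}\nu^{-k}$. Then $U$ is the ordered exponential of $G+\sum_{d>k}F_d$ over some interval $[0,T']$. Here $G$ consists of at most $2bknT\nu$ non-overlapping constant pulses, each proportional to one string of $B_k$, and $F_d=i\sum_{P\in B_d}f_{d,P}P$ satisfies*
$$\sum_{d>k}\sum_P\int|f_{d,P}|\,dt\le\mu,\qquad\sum_{d>k}d\sum_P\int|f_{d,P}|\,dt\le(k+2)\mu.\tag{6}$$

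*Proof.* For $k=0$ take $G=0$, $F_1=H$ and all other $F_d=0$. Now let $k\ge1$, and put $\delta_d=D^d/\nu\le1$ for $1\le d\le k$. Extend $H$ by zero to a duration $T'\le2T$ that is a multiple of $\delta_k$. The intervals of the grid with spacing $\delta_d$ are called $d$-intervals. Each contains $D^{d-1}$ of the 1-intervals.

For $A(t)=i\sum_Pa_P(t)P$ define
$$\|A\|_{\sup}=\max_{J,v}\sum_{P\ni v}\sup_{t\in J}|a_P(t)|,\qquad\|A\|_{\rm int}=\max_{J,v}\sum_{P\ni v}\int_J|a_P(t)|\,dt,$$
where $J$ ranges over the 1-intervals. If $A$ and $A'$ take values in $\mathcal L_a$ and $\mathcal L_{a'}$, then
$$\|[A,A']\|_{\rm int}\le2(a+a'+2)\|A\|_{\sup}\|A'\|_{\rm int}\le4(a+a')\|A\|_{\sup}\|A'\|_{\rm int}.\tag{7}$$
To see this, note that a pair of strings $P,P'$ contributes at $v$ only if they overlap and one of them contains $v$. If $v\in P$, we sum over the at most $a+1$ qubits at which $P'$ can meet $P$. The case $v\in P'$ is symmetric, and the commutator supplies the factor 2.

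Let $\Omega=\Omega_1+\dots+\Omega_k$, with absolutely continuous $\Omega_d(t)\in\mathcal L_d$ to be chosen, and set $\Omega_d=0$ for $d>k$. The generator of $e^{-\Omega(t)}U(t)$ is
$$\sum_{j\ge0}(-\operatorname{ad}_\Omega)^j\left(\frac H{j!}-\frac{\dot\Omega}{(j+1)!}\right)=\sum_{d\ge1}\left(F_d-\dot\Omega_d\right).\tag{8}$$
On the right we have grouped this absolutely convergent series by degree, giving $H$ degree 1 and giving $\Omega_d$ and $\dot\Omega_d$ degree $d$. Thus $F_1=H$, and for $d\ge2$ the term $F_d$ collects the commutators of total degree $d$. It lies in $\mathcal L_d$ and involves only $\Omega_1,\dots,\Omega_{d-1}$.

We choose the $\Omega_d$ recursively for $d\le k$. For every $d$-interval $I$ and every $P\in B_d$, place a pulse proportional to $iP$, with area $\int_If_{d,P}$, inside the first 1-interval of $I$. All pulses, for all $d$, are given disjoint time slots. Let $G_d$ be the sum of the pulses of degree $d$, and set
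$$\Omega_d(t)=\int_0^t(F_d-G_d)\,dt'.$$
Then $\Omega_d$ vanishes at the ends of every $d$-interval, so $\Omega(0)=\Omega(T')=0$. The generator (8) becomes $G+\sum_{d>k}F_d$ with $G=\sum_dG_d$. Each degree uses at most $bnD^dT'/\delta_d\le2bnT\nu$ pulses.

It remains to prove (6). By construction,
$$\|\Omega_d\|_{\sup},\ \|\dot\Omega_d\|_{\rm int}\le2D^{d-1}\|F_d\|_{\rm int}.\tag{9}$$
Put $u=2\delta_1$. We claim that both norms in (9) are at most $u^dQ^{\binom d2}$. This holds for $d=1$ because $\|H\|_{\rm int}\le\delta_1$.

For $d\ge2$, each composition $d=a_0+\dots+a_j$ with $j\ge1$ contributes at most two terms to $F_d$. By (7) and induction, each term has norm at most $\frac{(4d)^j}{j!}u^dQ^{\sum_i\binom{a_i}2}$. There are at most $2^{d-1}$ compositions, and $(4d)^j/j!\le e^{4d}$. Hence
$$\|F_d\|_{\rm int}\le(\kappa u)^d\max Q^{\sum_i\binom{a_i}2},\tag{10}$$
where the maximum is over compositions with at least two parts, all at most $k$. For such a composition $\sum_i\binom{a_i}2\le\binom{d-1}2$. Since $2D^{d-1}\kappa^d\le Q^{d-1}$, the claim follows from (9).

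For $d=k+1$ the exponent in (10) is at most $\binom k2$. Lowering one part by one lowers the exponent by at most $k-1$. For $d=k+1+l$ the exponent is therefore at most $\binom k2+l(k-1)$. The assumption $\nu\ge Q^k$ gives $\kappa uQ^{k-1}\le1/2$, so
$$\|F_{k+1+l}\|_{\rm int}\le2^{-l}E,\qquad E=(\kappa u)^{k+1}Q^{\binom k2}.$$
Thus $\sum_{d>k}\|F_d\|_{\rm int}\le2E$ and $\sum_{d>k}d\|F_d\|_{\rm int}\le2(k+2)E$. Summing over the $n$ qubits and at most $2T/\delta_1$ intervals proves (6), because
$$4nTE/\delta_1=nT\cdot8\kappa^{k+1}(2D)^k\,Q^{\binom k2}\nu^{-k}\le\mu.\qquad\square$$

*Proof of Theorem 3.* Put $S=\lceil nT\nu\rceil$ and $\phi=\mu/S$, so that $S\phi^2\le\zeta$. Divide $[0,T']$ into $S$ intervals, on each of which $\sum_{d>k,P}\int|f_{d,P}|\le\phi$. Independently in each interval, select a triple $(t,d,P)$ with density $|f_{d,P}(t)|/\phi$, and select nothing with the remaining probability. Insert the rotation $\exp(i\phi\operatorname{sgn}f_{d,P}(t)\,P)$ at time $t$ into the evolution generated by $G$, and call the result $V$. Each insertion splits at most one pulse, so Lemma 1 gives the stated mean gate count.

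Let $W(t)$ be generated by $G$, and put $\tilde F=W^\dagger(\sum_{d>k}F_d)W$. Then
$$U=W(T')\,U_S\cdots U_1,\qquad V=W(T')\,V_S\cdots V_1.$$
Here $U_j$ is generated by $\tilde F$ on the $j$th interval, and the $V_j$ are independent unitaries with $\|V_j-1\|\le\phi$. Both $U_j$ and $\mathbb EV_j$ are within $\phi^2/2$ of $1+\int\tilde F$, where the integral is over that interval. Therefore $\|\mathbb EV-U\|\le S\phi^2\le\zeta$.

For any state $\rho$, possibly including a reference system,
$$\mathbb E\,V\rho V^\dagger-U\rho U^\dagger=\mathbb E\,(V-U)\rho(V-U)^\dagger+(\mathbb EV-U)\rho U^\dagger+U\rho(\mathbb EV-U)^\dagger.$$
The last two terms have trace norm at most $\zeta$ each. The first term is positive and the left side is traceless, so the first term has trace norm at most $2\zeta$. This proves the first assertion.

For the second we use the matrix Azuma inequality [18, Theorem 7.1]. It states that a sum of $S$ Hermitian $M\times M$ martingale differences, each of norm at most $c$, has largest eigenvalue at least $s$ with probability at most $Me^{-s^2/(8Sc^2)}$. Revealing the $V_j$ in order writes $V-\mathbb EV$ as a sum of martingale differences of norm at most $2\phi$. Passing to Hermitian dilations gives
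$$\Pr\left[\|V-\mathbb EV\|\ge12\sqrt{n\zeta}\right]\le2^{n+1}e^{-9n/2}<\tfrac12.$$
The gate count exceeds three times its mean with probability at most $1/3$, so some realization satisfies both requirements. $\square$

Now take $\nu=\Phi(Q,169\xi)$ and let $k$ be the corresponding minimizer, which is allowed by (5). Then $\zeta=\epsilon/169$ in the randomized case and $\zeta=\epsilon^2/(169n)$ in the deterministic case. For both pairs $(N,\xi)$ of Theorem 1, on any graph satisfying the hypothesis of Theorem 3, we obtain
$$N=O\!\left(b\left(1+\frac{\ln\xi}{\ln Q}\right)nT\,\Phi(Q,169\xi)\right).\tag{11}$$

## V. Sufficiency Criterion for Incompressibility

Our lower bounds compare the number of small circuits with the number of distinguishable evolutions, following [3, 19]. This section shows that it is enough to find a random drive whose evolution is approximately linear in many independent signs. We begin with the count.

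**Lemma 2.** *Let $K\ge16$, and let $\mathcal U$ be a set of at least $\frac12e^{K/8}$ evolutions of drives of duration $T$.*

*(a) If $\|U-zU'\|_2>4\sqrt\epsilon$ for all distinct $U,U'\in\mathcal U$ and all $|z|=1$, then $N_{\rm ran}=\Omega(K/\ln(nK/\epsilon))$.*

*(b) If distinct members of $\mathcal U$ have channel distance greater than $4\epsilon$, then the same bound holds for $N_{\rm det}$.*

*Proof.* A circuit with at most $g$ gates touches at most $2g$ ancillas. Rounding each gate to an $(\epsilon/g)$-net of $U(4)$, which has size $(g/\epsilon)^{O(1)}$, changes the channel by at most $\epsilon$. There are $\exp O(g\ln((n+g)/\epsilon))$ rounded circuits. It therefore suffices to assign distinct rounded circuits, with $O(N)$ gates each, to the members of $\mathcal U$. In case (b) the triangle inequality does this.

In case (a), let $|U\rangle$ be the normalized Choi vector of $U$, and let $\rho$ be the Choi state of a random circuit approximating it. Then $\mathbb E\langle U|\rho|U\rangle\ge1-\epsilon$. By Markov's inequality, some realization has at most three times the mean gate count and has $\langle U|\rho|U\rangle\ge1-3\epsilon$. After rounding, the overlap is at least $1-4\epsilon$.

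Suppose that $U$ and $U'$ receive the same rounded circuit. The largest eigenvalue of $|U\rangle\langle U|+|U'\rangle\langle U'|$ is $1+|\langle U|U'\rangle|$, so $|\langle U|U'\rangle|\ge1-8\epsilon$. Then $\min_z\|U-zU'\|_2^2\le16\epsilon$, which forces $U=U'$. $\square$

For a random operator $A$ write $\|A\|_*=(\mathbb E\|A\|_2^2)^{1/2}$.

**Definition 5.** Let $q$ be a random unitary whose mean is a real multiple of the identity. A *model* for $q$, of *size* $\sigma$ and *relative error* $\eta$, is a random operator $\ell$ such that
$$\mathbb E\ell=0,\qquad\|\ell\|_*=\sigma,\qquad\|q-1-\ell\|_*\le\eta\sigma.$$
It is a *sign model with $K$ terms* if $\ell=i\theta\sum_{j=1}^Ks_jP_j$ for fixed distinct strings $P_j$ and independent uniform signs $s_j$. Its size is then $\theta\sqrt K$.

The next lemma shows that relative errors do not build up with the number of independent factors.

**Lemma 3.** *Let $(q_j,\ell_j)$, $1\le j\le R$, be independent pairs, where $\ell_j$ is a model for $q_j$ of size $\sigma_j$ and relative error $\eta\le1$. If $\sigma^2=\sum_j\sigma_j^2\le1/4$, then $\sum_j\ell_j$ is a model for $q_R\cdots q_1$ of size $\sigma$ and relative error $\eta+6\sigma$.*

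*Proof.* Write $q_j=c_j+\tilde q_j$ with $c_j=\mathbb Eq_j$, and put $\Pi_j=q_j\cdots q_1$ and $\Pi_0=1$. We have $2(1-c_j)=\|q_j-1\|_*^2\le4\sigma_j^2$. It follows that
$$\mathbb E\,\tilde q_j^\dagger\tilde q_j=1-c_j^2\le4\sigma_j^2,\qquad\|\Pi_j-1\|_*^2=2(1-c_1\cdots c_j)\le4\sigma^2.$$
Telescoping gives
$$\Pi_R-1-\sum_j\ell_j=\sum_j(\tilde q_j-\ell_j)+\sum_j\tilde q_j(\Pi_{j-1}-1)-\sum_j(1-c_j)\Pi_{j-1}.$$
The terms of the first sum are the centered versions of $q_j-1-\ell_j$. They are orthogonal, so this sum has norm at most $\eta\sigma$. The terms of the second sum are orthogonal martingale differences with squared norms $(1-c_j^2)\|\Pi_{j-1}-1\|_*^2$, so this sum has norm at most $4\sigma^2$. The third sum has norm at most $2\sigma^2$. $\square$

We write
$$[a;b]=\begin{pmatrix}a&-\bar b\\ b&\bar a\end{pmatrix}.$$
Both the operator norm and the normalized Hilbert–Schmidt norm of this matrix equal $(|a|^2+|b|^2)^{1/2}$. We can now state the criterion.

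**Lemma 4.** *Suppose a random drive of duration $T$ has evolution $Wq$, where $W$ is a fixed unitary. Let $K\ge16$ and $\eta=2^{-8}$.*

*(a) If $q$ has a sign model with $K$ terms, size $\sigma=17\sqrt\epsilon$ and relative error $\eta$, then $N_{\rm ran}=\Omega(K/\ln(nK/\epsilon))$.*

*(b) Suppose $q=u_1\cdots u_m$, where $u_h$ applies $u_h(x)\in SU(2)$ to qubit $h$, controlled by the computational basis state $x$ of the last $n-m$ qubits. Suppose each $u_h$ has a sign model $\ell_h$ with $K/m$ terms, size $\sigma=256\epsilon/m$ and relative error $\eta$. Assume that its strings are $X_h$ or $Y_h$ times a product of $Z$'s on the controls, and that all $K$ signs are independent. Then $N_{\rm det}=\Omega(K/\ln(nK/\epsilon))$.*

*Proof.* An event of probability at least $1/2$ realizes at least $2^{K-1}$ sign vectors. By Hoeffding's inequality, a Hamming ball of radius $K/4$ contains at most $2^Ke^{-K/8}$ vectors. We can therefore greedily select at least $\frac12e^{K/8}$ outcomes in the event whose sign vectors differ pairwise in at least $K/4$ places. We check the hypotheses of Lemma 2 for two selected outcomes, marking one with a prime.

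(a) Use the event $\|q-1-\ell\|_2\le2\eta\sigma$. Distinct strings are orthonormal, so $\|\ell-\ell'\|_2\ge\sigma$. Since $\ell$ and $\ell'$ are traceless,
$$\|(1+\ell)-z(1+\ell')\|_2\ge\max\{|1-z|,\ \sigma(1-|1-z|)\}\ge\sigma/2.$$
Hence $\|q-zq'\|_2\ge\sigma/2-4\eta\sigma>4\sqrt\epsilon$.

(b) Let $\langle\cdot\rangle$ denote the uniform average over $h$ and $x$, and omit these arguments. For fixed $h$ and $x$, the fourth moment of a sum of random signs gives $\mathbb E\|\ell\|^4\le3\sigma^4$. The event
$$\langle\|u-1-\ell\|^2\rangle\le4\eta^2\sigma^2,\qquad\langle\|\ell\|^4\rangle\le12\sigma^4$$
therefore has probability at least $1/2$.

For $f=\|\ell-\ell'\|$ we have $\langle f^2\rangle\ge\sigma^2$ and $\langle f^4\rangle\le(4\sigma)^4$. Hölder's inequality gives
$$\langle f\rangle\ge\langle f^2\rangle^{3/2}\langle f^4\rangle^{-1/2}\ge\sigma/16.$$
Consequently $\langle\|u-u'\|\rangle\ge\sigma/16-4\eta\sigma=3\sigma/64$.

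Put $\delta=\min_\pm\|u\pm u'\|$. Then
$$\|u-u'\|\le\delta+8\|u-1\|^2+8\|u'-1\|^2.$$
Indeed, $\delta=\|u-u'\|$ if both matrices are within $1/2$ of the identity, and otherwise the right side is at least 2. Both outcomes satisfy $\langle\|u-1\|^2\rangle\le4\sigma^2$, so $\langle\delta\rangle\ge3\sigma/64-64\sigma^2\ge\sigma/32$. Hence some $x$ has $\sum_h\delta_h(x)\ge8\epsilon$.

For this $x$, one of $\pm u_h^\dagger u_h'$ has eigenvalues $e^{\pm i\phi_h}$ with $\delta_h\le\phi_h\le\pi/2$. Some subset of the $\phi_h$ has sum $\psi\in[8\epsilon,\pi/2]$: take one angle if it is large enough, and otherwise add angles until the sum reaches $8\epsilon$. Thus $q^\dagger q'$ has two eigenvectors whose phases differ by $2\psi$. On their equal superposition, the outputs of $q$ and $q'$ have trace distance $\sin\psi>4\epsilon$. $\square$

## VI. Hard Drives on the Complete Graph

We now construct drives that store information at the bottom of the hierarchy of time scales used in Sec. IV.

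**Theorem 4.** *Let $\Gamma$ be complete, and put $C_0=1296$ and $C_1=2^{36}C_0$. For an integer $m\ge2^{12}$, let $y=mT/(289\epsilon)$ in the randomized case and $y=m^2T/(256\epsilon)^2$ in the deterministic case. Let $k=\lfloor\sqrt{\ln y/\ln(C_1m)}\rfloor$. If $(k+2)m\le n/2$, then, with $(N,\xi)$ as in Theorem 1,*
$$N\ge e^{-O(k)}\,mT\,\Phi(m,y)/\ln\xi.$$

The construction uses a group commutator. For $q=[a;b]\in SU(2)$ and $A=e^{i\alpha Z}$, direct multiplication gives
$$q^\sharp:=AqA^{-2}q^{-1}A=\left[\,1+|b|^2(e^{4i\alpha}-1)\ ;\ -2i\sin(2\alpha)\,\bar ab\,\right].\tag{12}$$
Given $\ell=[0;w]$, put $\ell^\sharp=[0;-2i\sin(2\alpha)w]$ and $\lambda=2|\sin2\alpha|=|e^{4i\alpha}-1|$. Then
$$\|q^\sharp-1-\ell^\sharp\|\le\lambda\left(|b|^2+|a-1||b|+|b-w|\right)\le\lambda\left(2\|q-1\|^2+\|q-1-\ell\|\right).\tag{13}$$

**Lemma 5.** *Let $k\ge1$, $(k+2)m\le n/2$ and $1/m\le\tau\le2^{-12}$. Let $0<\sigma\le1/2$ satisfy*
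$$\sigma^2\le T\tau^{2k+1}(C_0m)^{-k^2}.\tag{14}$$
*There is a random drive of duration $T$ with evolution $Wu_1\cdots u_m$, where $W$ is fixed and the $u_h$ are independent controlled operations as in Lemma 4(b). Each $u_h$ has a sign model of the form described there, with $\lfloor T/2\tau\rfloor m^k$ terms, size $\sigma$ and relative error $8\tau+6\sigma$.*

*Proof.* We call qubits $1,\dots,m$ *hubs*. We also use $k+1$ data registers, with qubits $(j,a)$ for $0\le j\le k$ and $a\in\mathbb Z_m$, and a label register of $\lfloor n/2\rfloor$ cyclically indexed qubits. Data and label qubits enter only through $Z$, so they may be treated as classical signs. For hub $h$, let $x_{j,a}$ be the sign on qubit $(j,a+h)$.

*Construction.* Put $t_j=(\tau/3)(3m)^{j-k+1}$ for $0\le j<k$, and choose $0<\beta\le t_0/m$. We define the following operations on a hub. Each $s$ is a fresh uniform sign.

- A *leaf* of index $a$ is $\exp(i\beta sx_{0,a}X)$, applied during a time $t_0/m$.
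- A *0-block* is a product of $m$ leaves, one of each index. It lasts $t_0$.
- For $1\le j\le k$, a *$j$-gadget* of index $a$ is $q^\sharp$, where $q$ is a fresh $(j-1)$-block and $\alpha=sx_{j,a}t_{j-1}/4$. The inverse $q^{-1}$ is obtained by reversing and negating the pulses of $q$. The gadget lasts $3t_{j-1}$.
- For $1\le j<k$, a *$j$-block* is a product of $m$ independent $j$-gadgets, one of each index. It lasts $3mt_{j-1}=t_j$.

Each hub runs $R=\lfloor T/2\tau\rfloor$ independent $k$-gadgets, each lasting $\tau$. Their indices cycle through $\mathbb Z_m$, and we call one cycle a round. Between rounds, hub $h$ receives the pulse $\exp(i\frac\pi4Z_hZ_{g+h})$. Here $g+h$ is a label qubit, and $g$ is the bit that changes at this step of a Gray code. There are at most $\lceil T/2\rceil$ rounds, so by (4) the code has enough words.

The total duration is at most $R\tau+R/m\le T$, and we pad it with idle time. All hubs follow the same schedule with independent signs. Because of the shifts by $h$, the active couplings form a matching at every instant, so (3) holds.

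Moving the label pulses to the end gives the fixed unitary $W$. It also conjugates each $k$-gadget by the earlier label pulses on its hub. We let $u_h$ be the product of these conjugated gadgets.

*Means.* Fix $x$. The variables $sx_{j,a}$ are independent uniform signs, so the distribution of any leaf, block or gadget does not depend on $x$. Conjugating the hub by $Z$ reverses all leaf signs, and conjugating it by $X$ reverses all gadget signs. The mean therefore commutes with $X$ and $Z$, and so is a scalar. It is real because matrices in $SU(2)$ have real trace. Thus Definition 5 applies at every stage.

*Models.* We model a leaf by $i\beta sx_{0,a}X$, a product by the sum of its models, and a gadget by $\ell^\sharp$. A $j$-gadget multiplies the lower-left entry of the model by $-isx_{j,a}\lambda_j$, where
$$\lambda_j=2\sin(t_{j-1}/2)\in[t_{j-1}/2,\ t_{j-1}].$$
Conjugation by a label pulse multiplies that entry by $\pm i$ times the sign of the label qubit.

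Every leaf therefore contributes one string to the model of $u_h$, with a coefficient of modulus $\theta=\beta\lambda_1\cdots\lambda_k$. This string is $X_h$ or $Y_h$, times one $Z$ in each data register, times the label $Z$'s given by the Gray word of its round. These factors identify the leaf, so the $Rm^k$ strings are distinct. Their signs are independent and uniform, because each contains its own leaf sign as a factor.

*Errors.* A leaf has relative error at most $\beta\le t_0$. By induction, the model of a $j$-block has size at most $t_j$. Forming a $j$-block thus adds at most $6t_j$ to the relative error, by Lemma 3.

A $j$-block $q$ always satisfies $\|q-1\|\le t_j$, and $\|q-1\|_*$ is at most twice the size of its model. By (13), forming a gadget from it adds at most $4t_j$ to the relative error. A $k$-gadget therefore has relative error at most $11\sum_jt_j\le8\tau$. One more application of Lemma 3 gives $8\tau+6\sigma$ for $u_h$.

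*Size.* At the largest allowed value $\beta=\tau(3m)^{-k}$ we have
$$\theta\ge6^{-k}\tau^{k+1}(3m)^{-k(k+1)/2}.$$
Since $R\ge T/4\tau$, the squared size of the model of $u_h$ is then
$$Rm^k\theta^2\ge\frac{T\tau^{2k+1}m^{-k^2}}{4\cdot36^k\,3^{k(k+1)}}\ge T\tau^{2k+1}(C_0m)^{-k^2}.$$
Reducing $\beta$ gives any size allowed by (14). $\square$

*Proof of Theorem 4.* For small $\epsilon_0$ we have $y\ge C_1m$, so $k\ge1$. Put
$$\tau_1=\left((C_0m)^{k^2}/y\right)^{1/(2k+1)},\qquad\tau=\max\{\tau_1,1/m\}.$$
The inequalities $(C_1m)^{k^2}\le y<(C_1m)^{(k+1)^2}$ give $C_1^{-(k+1)}/m\le\tau_1\le2^{-12}$. Hence $\tau$ is allowed in Lemma 5, it satisfies $\tau\le C_1^{k+1}\tau_1$, and (14) holds with $\sigma^2=T/y$.

In the deterministic case $\sigma=256\epsilon/m$, and Lemma 4(b) applies. In the randomized case $\sigma^2=289\epsilon/m$. Lemma 3 then gives $u_1\cdots u_m$ a sign model of size $17\sqrt\epsilon$, and Lemma 4(a) applies. In both cases the relative error is at most $2^{-9}+O(\sqrt\epsilon)\le2^{-8}$.

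The number of terms is
$$K=m\lfloor T/2\tau\rfloor m^k\ge e^{-O(k)}mT\left(m^{k(k+1)}y\right)^{1/(2k+1)}\ge e^{-O(k)}mT\,\Phi(m,y).$$
Finally, $K\le Tm^{k+2}\le Ty^3$ and $y\le\xi$, so $\ln(nK/\epsilon)=O(\ln\xi)$. $\square$

## VII. Smooth Drives on Lattices

On a lattice a qubit has few neighbors, so we store the information in long strings. Small rotations about long strings can be produced exactly by short pulses. This observation is due to Clinton, Bausch and Cubitt [20], and we prove the version we need.

**Lemma 6.** *Let $p$ be a power of two, and let the support of $P$ be $p+1$ consecutive vertices of a path. If $4|\theta|^{1/p}\le1$, then $e^{i\theta P}$ is a product of at most $p^3$ nearest-neighbor rotations with angles of modulus at most $4|\theta|^{1/p}$.*

*Proof.* For $0<\theta\le1$, choose $\beta\in(0,\pi/2)$ with $\sin^2\beta=\sin(\theta/2)$, so that $\beta\le2\sqrt\theta$. Taking $q=e^{i\beta X}$ and $\alpha=\beta/2$ in (12) gives
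$$q^\sharp=\cos\theta+2i\sin^2\!\beta\cos\beta\,(\sin\beta\,Z-Y).$$
The axis lies in the $YZ$ plane, within an angle $\beta$ of $-Y$. Conjugation by $e^{i\gamma X}$ for some $|\gamma|\le\beta/2$ turns $q^\sharp$ into $e^{-i\theta Y}$. Hence $e^{\pm i\theta Y}$ is a product of seven rotations about $X$ and $Z$ with angles of modulus at most $2\sqrt\theta$. The same holds with any two anticommuting strings in place of $X$ and $Z$.

For $p\ge2$, split $P$ at its middle vertex, and give the two halves the other two Pauli matrices at that vertex. This writes $P=\pm iP'P''$, where $P'$ and $P''$ anticommute and each has $p/2+1$ consecutive vertices as its support. After $\log_2p$ such steps there are $7^{\log_2p}\le p^3$ rotations, with angles of modulus at most $4|\theta|^{1/p}$. $\square$

*Proof of Theorem 2.* By Appendix B we may take $D=16\Delta$ and $b=8$ in (11). Since $n^2T/\epsilon^2\le e^{2L}$, the upper bound follows from (5).

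For the lower bound, fix a smooth function $f$ supported in $(0,1)$ with integral 1. Let $C_r\ge1$ bound $f$ and its first $r$ derivatives. For $0<|\phi|\le1$, the pulse $(\phi/t_*)f(t/t_*)$ with $t_*=C_r|\phi|^{1/(r+1)}$ is $r$-smooth and produces a rotation by $\phi$.

Let $p$ be the largest power of two not exceeding $\sqrt{L/(3r+3)}$. Put $B=p+1+\lceil\log_2T\rceil$. Then $B=O(L)$, and $B\le n$ by (4). Cut the path into $\lfloor n/B\rfloor$ segments, each with $p+1$ working qubits followed by $\lceil\log_2T\rceil$ label qubits. The segments are driven in parallel.

Consider the $2^p$ strings with $Z$ on the first working qubit and $X$ or $Y$ on each of the others. One round applies $e^{i\theta sP}$ for every such string $P$, with fresh signs $s$. Between rounds we apply a CNOT from a label qubit, chosen by a Gray code, to the first working qubit. Using swaps, this takes time $O_r(B)$.

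If a round lasts at most unit time, we can fit $R$ rounds into time $T$, where $1\le R\le T$ and $R=\Omega_r(T/B)$. Put
$$K=\lfloor n/B\rfloor R\,2^p=\Omega_r(nT2^p/L^2),\qquad\theta=17\sqrt{\epsilon/K}.$$
For large $L$ we have $\theta\le e^{-L/3}$. By Lemma 6 and $L\ge(3r+3)p^2$, a round lasts at most
$$2^pp^3C_r\left(4e^{-L/(3p)}\right)^{1/(r+1)}\le4C_r\,p^3(2/e)^p\le1,$$
as required.

Moving the CNOTs to the end writes the evolution as $W\prod_{j=1}^Ke^{i\theta s_jP_j}$. The $P_j$ are distinct, because each round acquires its own product of label $Z$'s. By Lemma 3 the product has a sign model of size $17\sqrt\epsilon$ and relative error at most $\theta+102\sqrt\epsilon\le2^{-8}$. Lemma 4(a) now gives $N_{\rm ran}=\Omega_r(nT2^p/L^3)$, using only $r$-smooth drives. Since $p\ln2\ge\frac15\sqrt{L/(r+1)}$, the stated bound follows for large $L$. $\square$

## VIII. Almost Linear Scaling

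We now choose the parameters in the bounds of Secs. IV and VI. On the complete graph, Appendix B allows any integer $D\ge2$ with $b=3e^{3n/D}$.

*Proof of Theorem 1.* (a) We have $\xi\le n^{2a+2}$. Taking $D=n$ in (11) and using the last inequality of (5) gives the upper bound.

For the lower bound, put $k_a=\lceil\sqrt{4a+4}\rceil$ and $m=\lfloor n/(2k_a+4)\rfloor$. For large $n$ we have $m\ge\sqrt n$, so $\ln y/\ln m\le4a+4$. Hence $k\le k_a$ and Theorem 4 applies. The ratios $n/m$ and $\xi/y$ are bounded in terms of $a$, so (5) gives $\Phi(n,\xi)=O_a(\Phi(m,y))$.

(b) By (4), $L\le n$ for large $n$, and so $\ln(n/\sqrt L)\ge\frac12\ln n$. Taking $D=\lceil n/\sqrt L\rceil$ in (11) and using (5) gives
$$\ln(N/T)\le\sqrt{\left(L+O(1)\right)\left(\ln(n/\sqrt L)+O(1)\right)}+O(\sqrt L+\ln n).$$
In Theorem 4 take $m=\lfloor n/(2\sqrt L+4)\rfloor$, which is allowed because $k\le\sqrt L$. With (5) this gives
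$$\ln(N/T)\ge\sqrt{\left(L-O(\ln n)\right)\left(\ln(n/\sqrt L)-O(1)\right)}-O(\sqrt L+\ln n).$$
Both $\sqrt L$ and $\ln n$ are $o(\sqrt{L\ln n})$, which proves (b). $\square$

Nielsen's geometric complexity [7, 21] measures a unitary by the length of the shortest path that generates it. We use paths generated by strings of weight one and two, with length $\int\sum_P|h_P|\,dt$.

**Corollary 1.** *Let $M(C,\epsilon)$ be the largest number of gates needed to approximate, within $\epsilon$, a unitary generated by a path of length at most $C$. Suppose that $C\ge n$, $\epsilon\le\epsilon_0$ and $C/\epsilon\le2^{n/3}$. If $n\to\infty$ and $L=\ln(C/\epsilon^2)$ satisfies $L/\ln n\to\infty$, then*
$$M(C,\epsilon)=C\exp\left[(1+o(1))\sqrt{L\ln(n/\sqrt L)}\right].$$

*Proof.* Parametrized by length, a path of length $C$ is a drive of duration $C$. Conversely, a drive of duration $C/n$ has length at most $C$. Apply Theorem 1(b) to both durations. Factors polynomial in $n$ are absorbed by the $o(1)$. $\square$

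Using the Euclidean norm of the coefficients changes lengths by a factor $O(n)$, so the corollary also holds for that metric. At fixed $\epsilon$ it gives $M=C^{1+o(1)}$. For $C=2^{n/4}$ it gives $M/C=\exp\Theta(\sqrt{n\ln n})$. The polynomial equivalence of [7, 9] therefore sharpens, for these metrics, to an almost linear bound, while no bound of the form $C\,\mathrm{poly}(n)$ is possible.

## IX. Conclusions

We have found the worst-case cost of decomposing the ordered exponential of a two-local Hamiltonian with arbitrary time dependence. For all-to-all couplings the bounds match to within a logarithm when $T/\epsilon$ is polynomial in $n$. For larger $T/\epsilon$, up to $2^{n/3}$, they match in the leading constant of the exponent of the overhead. Ancilla-free product formulae attain these bounds.

On lattices, the overhead $\exp\Theta(\sqrt{\log(nT/\epsilon)})$ has the same form as the one obtained in [1] from infinitely many derivatives. It is attainable with no derivatives, and it remains necessary with any fixed number of them.

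The lower bounds are proved by counting and do not identify an explicit hard drive. It remains open to remove the logarithm in Theorem 1(a), and to determine the constant in the exponent of Theorem 2 as a function of the lattice and of $r$.

## Appendix A: Derivation of Bounds on $\Phi$

Write $\xi=q^z$. The $k$th expression in Definition 3 is $q^{g_k(z)}$, where
$$g_k(z)=\frac{k(k+1)+z}{2k+1}.$$
This linear function agrees with $\sqrt z$ at $z=k^2$ and at $z=(k+1)^2$. By concavity, it is at most $\sqrt z$ between these points and at least $\sqrt z$ elsewhere. The minimum is therefore attained at $k=\lfloor\sqrt z\rfloor$, where $k\le g_k(z)\le\sqrt z<k+1$. This proves the first chain of inequalities in (5). The last inequality follows by using this same $k$ in the definition of $\Phi(\lambda q,\lambda'\xi)$.

## Appendix B: Counting Strings

Suppose $\Gamma$ has maximum degree $\Delta$. A connected set of $s+1$ vertices is specified by a root, one of at most $4^s$ rooted plane trees, and a choice of neighbor for each of the $s$ edges. Such a set supports at most $4^{s+1}$ strings. Hence
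$$|B_d|\le\sum_{s=0}^dn(4\Delta)^s4^{s+1}\le8n(16\Delta)^d.$$
On the complete graph, for every integer $D\ge2$,
$$|B_d|=\sum_{s=0}^d\binom n{s+1}3^{s+1}\le3n\sum_{s=0}^d\frac{(3n)^s}{s!}\le3e^{3n/D}\,nD^d.$$
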